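\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{mainthm}{Theorem}
\newtheorem{maincor}{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\ddb}{\sqrt{-1}\,\partial\bar\partial}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\eps}{\epsilon}

\begin{document}
\title{Asymptotic expansions of singular K\"ahler--Einstein metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the higher regularity of the singular metrics that arise as noncollapsed limits of polarized K\"ahler--Einstein manifolds. We prove that the K\"ahler potential has a complete asymptotic expansion at every point where the space is locally biholomorphic to its tangent cone. The singularity need not be isolated, and nothing is assumed about the singularities of the link. At every point, conical or not, we prove that the potential can be differentiated any number of times along holomorphic vector fields. In particular, the singular hyperk\"ahler metric on a smoothable projective symplectic variety is polyhomogeneous at each of its points.
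\end{abstract}

\section{Introduction}

Let $(Z,\omega)$ be a noncollapsed pointed Gromov--Hausdorff limit of compact polarized K\"ahler--Einstein (KE) manifolds of complex dimension $n\ge2$. We call $Z$ a \emph{limit space}. By Donaldson and Sun \cite{DS}, $Z$ is a normal analytic space with log terminal singularities, and $\omega$ is a smooth KE metric on its regular set $\cR$. Each $x\in Z$ has a unique tangent cone $(C,o)$. This is an affine variety with a Ricci-flat cone metric
\[
\omega_C=\tfrac12\ddb r^2,\qquad g_C=dr^2+r^2g_Y .
\]
We say that $x$ is \emph{conical} if the germs $(Z,x)$ and $(C,o)$ are biholomorphic. This is an algebraic condition: by \cite{LWX} it holds whenever $(Z,x)$ is the germ of a K-polystable Fano cone.

One would like a substitute for the Taylor series of $\omega$ at a singular point. For metrics with an edge singularity along a smooth divisor, Jeffres, Mazzeo and Rubinstein \cite{JMR} found one. They showed that the potential is \emph{conormal}, meaning infinitely differentiable along vector fields tangent to the divisor, and \emph{polyhomogeneous}, meaning that it has a complete expansion in powers of the distance to the divisor and its logarithm. Their proof rests on a parametrix in the edge calculus \cite{Ma}, and on Donaldson's observation \cite{D} that the mixed complex derivatives of a function behave better than its full Hessian.

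For singularities of the variety itself, the leading term is understood. Hein and Sun \cite{HS} proved polynomial convergence to $\omega_C$ for a large class of isolated conical points. Chiu and Sz\'ekelyhidi \cite{CS} proved it, at the level of potentials, at all conical points. When the link $Y$ is smooth, one can pass from there to a full expansion by the usual analysis on cones. When the singularity is not isolated, $Y$ is singular, and a parametrix construction would need a precise model of $g_Y$ near each of its singular points. No such model is known in general.

We show here that no model is needed. Let $\rho(x)$ be the supremum of the $s\le1$ such that $B(x,s)\subset\cR$ and $|\mathrm{Rm}|\le s^{-2}$ on $B(x,s)$, and put $\rho=0$ on the singular set.

\begin{mainthm}[Asymptotic expansion]\label{T1}
Let $x$ be a conical point of a limit space $(Z,\omega)$, with tangent cone $C$ and link $Y$. There is a biholomorphism of germs $\Phi:(C,o)\to(Z,x)$ such that $\Phi^*\omega=\omega_C+\ddb u$, where
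\begin{equation}\label{exp}
u\sim\sum_\lambda u_\lambda,\qquad
u_\lambda=\sum_{l=0}^{N_\lambda}b_{\lambda l}(y)\,r^\lambda(\log r)^l .
\end{equation}
The exponents $\lambda$ exceed $2$, and only finitely many lie below any given bound. The $b_{\lambda l}$ are Lipschitz on $Y$ and smooth on its regular part. For all $\nu$ and all $\eps>0$,
\begin{equation}\label{exp0}
\Big|u-\sum_{\lambda<\nu}u_\lambda\Big|\le Cr^{\nu-\eps}
\end{equation}
near $o$, uniformly up to the singular set. Moreover, for all $j$ and $M$,
\begin{equation}\label{exp2}
\Big|\nabla^j\Big(\Phi^*\omega-\omega_C-\sum_{\lambda<\nu}\ddb u_\lambda\Big)\Big|
\le Cr^{\nu-2-\eps}\rho^{-j}\qquad\text{on }\{\rho\ge r^M\}
\end{equation}
for small $r$. Here the norms, $\nabla$ and $\rho$ are those of $\omega_C$.
\end{mainthm}

If $C=\CC^k\times C'$, so that $x$ lies on an edge of arbitrary codimension, each $u_\lambda$ is a polynomial in the $\CC^k$ variables (Proposition~\ref{edge}). Then \eqref{exp} is a Taylor expansion along the edge and a polyhomogeneous expansion transverse to it.

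Some hypothesis on $x$ is needed, since at a general point the convergence to the tangent cone need not be polynomial \cite{Zh}. Conormality, however, holds everywhere.

\begin{mainthm}[Conormal regularity]\label{T2}
Let $\varphi$ be a bounded potential for $\omega$ on an open subset $U$ of a limit space. Let $V_1,\dots,V_k$ be real parts of holomorphic vector fields on $U\cap\cR$. Then $V_1\cdots V_k\varphi$ extends to a locally Lipschitz function on $U$, and
\[
\big|\nabla^j\ddb(V_1\cdots V_k\varphi)\big|\le C_{j,\eps}\,\rho^{-j-\eps}
\]
on compact subsets of $U$, for all $j\ge0$ and $\eps>0$.
\end{mainthm}

Namikawa and Odaka \cite{NO} showed that if a polarized projective symplectic variety has a polarized smoothing, then it is a limit space and all of its points are conical. This gives the following.

\begin{maincor}
The singular hyperk\"ahler metric on a polarized projective symplectic variety with a polarized smoothing has an expansion \eqref{exp} at every point.
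\end{maincor}

The linear theory behind both theorems is a form of Donaldson's observation that holds on all limit spaces. On a Ricci-flat K\"ahler cone, harmonic functions of subquadratic growth are pluriharmonic \cite{HS,Ch}. It follows by a blow-up argument that a function with bounded Laplacian differs from a pluriharmonic function by $O(s^{2-\eps})$ on every ball of radius $s$. Hence its complex Hessian lies in every $L^p$.

The nonlinear estimate uses the compactness scheme of \cite{CS}, which is based on Savin's theorem \cite{Sa}. The main new point is to run this scheme at every point of the cone, and only up to order $2-\eps$. Below order two there are no automorphisms or deformations of tangent cones to control, so the argument works at arbitrary singularities. The price is that a perturbation of size $\delta$ may grow to size $\delta s^{-\eps}$ at scale $s$. But $\eps$ is arbitrary, so the equation remains nearly linear down to the scale $\delta^M$, for every $M$. What happens below that scale changes the potential by $O(\delta^\infty)$, and an asymptotic expansion cannot detect it.

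These results do not settle the regularity problem for all singular KE metrics. We treat only limits of smooth KE manifolds, so boundary divisors and non-smoothable varieties are not covered, and our theorems complement those of \cite{JMR} without containing them. At non-conical points we obtain conormality but no expansion.

Section~\ref{S2} collects the results that we quote, and Section~\ref{S3} contains the linear analysis. Theorem~\ref{T2} is proved in Section~\ref{S4}, the nonlinear estimate in Section~\ref{S5}, and Theorem~\ref{T1} in Section~\ref{S6}.

\section{Preliminaries}\label{S2}

We write $\Delta=\operatorname{tr}_\omega\ddb$, which is half of the Riemannian Laplacian. Unless we say otherwise, functions are defined on the regular set, and equations, integrals and suprema refer to that set.

\subsection{Limit spaces}

Fix $\kappa>0$. Consider the pointed compact KE manifolds $(X,\omega,x_0)$ with the following properties: the Einstein constant lies in $[-1,1]$; the diameter is at least $10$; $\Vol B(x_0,s)\ge\kappa s^{2n}$ for $s\le1$; and $[\omega]=2\pi a\,c_1(L)$ for a line bundle $L$ and a real number $a\ge1$. Let $\cK=\cK(n,\kappa)$ be their closure in the pointed Gromov--Hausdorff topology. Convergence is understood to include that of the complex structures on the regular sets.

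The class $\cK$ is compact, and is preserved by dilations with factor at least one. Moving the base point within $B(x_0,2)$ only replaces $\kappa$ by some $\kappa'(n,\kappa)$. After a dilation, every pointed limit space lies in some $\cK(n,\kappa)$. We use the following facts, in which the constants depend only on $n$ and $\kappa$ unless we indicate otherwise.

\begin{enumerate}
\item[(A)] \cite{An,CC} Convergence in $\cK$ is smooth on compact subsets of the regular set of the limit, and the geometry near $x$ is bounded to all orders at the scale $\rho(x)$. Tangent cones are metric cones. Call a scale $s$ \emph{$\eta$-conical} at $x$ if $B(x,s/\eta)$ is within Gromov--Hausdorff distance $\eta s$ of a ball about the vertex of a metric cone. If $1\ge s_0>s_1>\cdots$ and $s_{k+1}\le s_k/2$, then at most $K(n,\kappa,\eta)$ of the $s_k$ fail to be $\eta$-conical at a given $x\in B(x_0,1)$.

\item[(B)] \cite{CN} $\Vol\big(\{\rho<s\}\cap B(x_0,2)\big)\le Cs^3$.

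\item[(C)] \cite{CC,Ji} Balls of radius $s$ in $B(x_0,2)$ have volume comparable to $s^{2n}$, and the Sobolev inequality holds for functions supported in them. Weak subsolutions satisfy the mean value inequality. A harmonic function $h$ on $B(x,s)$ has Lipschitz constant at most $Cs^{-1}\sup|h|$ on $B(x,s/2)$.

\item[(D)] \cite[Theorem 1.1 and \S2]{DS} Each $Z\in\cK$ is a normal log terminal analytic space whose smooth locus is $\cR$. Suppose that $(Z_j,x_j)\to(Z,x_0)$. After passing to a subsequence, the metrics $\omega_j$ have continuous potentials, on balls of a fixed radius about $x_j$, which converge uniformly to a potential for $\omega$. Every germ of a holomorphic function at $x_0$ is, on a small enough ball, a uniform limit of holomorphic functions on the corresponding balls of $Z_j$.
\end{enumerate}

We note three consequences. First, $\rho$ is $1$-Lipschitz. So by (B) there are cutoff functions $\chi_\sigma$, equal to $0$ on $\{\rho\le\sigma\}$ and to $1$ on $\{\rho\ge2\sigma\}$, with
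\begin{equation}\label{cut}
\int_{B(x_0,2)}|\nabla\chi_\sigma|^{5/2}\le C\sigma^{1/2}.
\end{equation}
Thus the singular set has capacity zero. By Caccioppoli's inequality, a bounded harmonic function on $U\cap\cR$ extends to a harmonic function on $U$.

Second, let $G_B$ be the minimal nonnegative Green operator of $-\Delta$ on $B\cap\cR$, where $B$ is a ball of radius $s$. The Sobolev inequality gives
\begin{equation}\label{green}
\sup|G_Bg|\le C_q\,s^{2-2n/q}\|g\|_{L^q(B)}\quad(n<q\le\infty),\qquad
\|G_Bg\|_{L^1}\le Cs^2\|g\|_{L^1}.
\end{equation}
The second bound is dual to the case $q=\infty$ of the first.

Third, a pluriharmonic function $F$ on $U\cap\cR$ is locally bounded on $U$. Indeed, both $F$ and $-F$ extend as plurisubharmonic functions, because $Z$ is normal \cite{GR}.

\subsection{Cones}

Suppose that $(C,o)\in\cK$ is a metric cone with link $Y$, and write $B_s=B(o,s)$. The regular part is a Ricci-flat K\"ahler cone with potential $r^2/2$. The field $\xi=J(r\partial_r)$ is Killing, and $\zeta=\frac12(r\partial_r-\sqrt{-1}\,\xi)$ is holomorphic with $\nabla_i\zeta^k=\delta_i^k$.

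The Laplacian $\Delta_Y$ of the link has discrete spectrum, and harmonic functions on $C$ can be expanded by separation of variables \cite{Di}. Let $\Sigma$ be the set of degrees of the locally bounded homogeneous harmonic functions. By (C), $\Sigma\subset\{0\}\cup[1,\infty)$. If $h$ is harmonic on $B_1$, with homogeneous components $h_\lambda$, then for each $\gamma$
\begin{equation}\label{sep}
|h_\lambda|\le C_\lambda r^\lambda\sup|h|,\qquad
\Big|h-\sum_{\lambda<\gamma}h_\lambda\Big|\le C_\gamma r^\gamma\sup|h|\quad\text{on }B_{1/2}.
\end{equation}
If $h$ is pluriharmonic, then so is each $h_\lambda$, as one sees by successive blow-ups at $o$. In that case $h-h(o)$ is also the real part of the bounded holomorphic function $2\int_0^1(\zeta h)(t\,\cdot)\,dt/t$.

\subsection{Function spaces}

Let $U$ be an open subset of a limit space. We write $\cP(U)$ for the real parts of holomorphic functions on $U$. Let $\cB(U)$ consist of the smooth tensors $T$ on $U\cap\cR$ such that
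\[
|\nabla^jT|\le C_{j,\eps}\,\rho^{-j-\eps}\qquad\text{for all }j\ge0,\ \eps>0,
\]
on each compact subset of $U$. This class is closed under products and contractions. By (B), it is contained in $L^q_{\rm loc}$ for every $q<\infty$. Finally, let $\cD(U)$ consist of the functions $v$ that are smooth on $U\cap\cR$, are locally bounded on $U$, and satisfy $\Delta v\in\cB(U)$.

\section{Linear analysis}\label{S3}

\subsection{Harmonic functions of subquadratic growth}

The next lemma is found in \cite{HS} for smooth links, and is due to Chiu \cite{Ch} for singular ones. We include a short proof.

\begin{lem}\label{liou}
On a cone $(C,o)\in\cK$, every real homogeneous harmonic function of degree $\lambda<2$ lies in $\cP(C)$.
\end{lem}

\begin{proof}
The field $\xi$ preserves the finite-dimensional space of complex harmonic functions of degree $\lambda$, because these functions are locally Lipschitz. By \eqref{cut} it acts skew-adjointly for the measure $dm=e^{-r^2/2}\omega^n$. So this space is spanned by functions $h$ with $\zeta h=ah$ and $\bar\zeta h=bh$, where $a,b$ are real and $a+b=\lambda$. It suffices to show that each such $h$ is holomorphic or antiholomorphic. After conjugating we may assume that $a<1$.

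Put $T=\partial h$. Ricci-flatness gives $g^{i\bar\jmath}\nabla_{\bar\jmath}\nabla_iT=0$, and $\nabla_\zeta T=(a-1)T$. For $\chi$ with compact support in $\cR$, integration by parts gives
\[
\int\chi^2|\nabla^{1,0}T|^2dm\le(a-1)\int\chi^2|T|^2dm+C\int\chi|\nabla\chi|\,|T|\,|\nabla^{1,0}T|\,dm .
\]
Hence $(1-a)\int\chi^2|T|^2dm\le C\int|\nabla\chi|^2|T|^2dm$. The form $T$ is locally bounded and grows at most polynomially, so by \eqref{cut} we may let $\chi\to1$. This gives $T=0$.
\end{proof}

\subsection{The basic estimate}

\begin{prop}\label{lin}
Let $0<\eps<1$, $q=2n/\eps$ and $(Z,x_0)\in\cK$. Suppose that $A=\sup|v|+\|\Delta v\|_{L^q}$ is finite on $B(x_0,1)$. Then for each $x\in B(x_0,\frac12)$ and $s\le\frac12$ there is $\ell\in\cP(B(x,s))$ with
\[
|v-\ell|\le C(n,\kappa,\eps)\,A\,s^{2-\eps}\qquad\text{on }B(x,s).
\]
\end{prop}

\begin{proof}
\emph{Step 1.} We claim that there is $\eta\in(0,\frac12)$ with the following property. Suppose that the scale $1$ is $\eta$-conical at $x$, and that $|v|\le t$ and $\|\Delta v\|_{L^q}\le\eta t$ on $B(x,1)$. Then there are $\theta\in[\eta,\frac12]$ and $\ell\in\cP(B(x,\theta))$ with
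\begin{equation}\label{step}
|v-\ell|\le\theta^{2-\eps}t\qquad\text{on }B(x,\theta).
\end{equation}

If not, take counterexamples $(Z_j,x_j,v_j,t_j)$ with $\eta_j\to0$. A subsequence of $(Z_j,x_j)$ converges to a cone $(C,o)$. By \eqref{green}, $v_j/t_j$ differs by $o(1)$ from a bounded harmonic function. So by (C) we may assume that
\begin{equation}\label{conv}
v_j/t_j\to h\ \text{ locally uniformly on }B_1,\qquad h\text{ harmonic}.
\end{equation}
By \eqref{sep} and Lemma~\ref{liou}, $h=\ell+O(r^2)$ with $\ell\in\cP(C)$. Choose $\theta$ so small that $|h-\ell|\le\frac12\theta^{2-\eps}$ on $B_{2\theta}$, and that (D) provides $\ell_j\in\cP(B(x_j,2\theta))$ converging uniformly to $\ell$. Then \eqref{step} holds for large $j$ with $t_j\ell_j$, a contradiction.

\emph{Step 2.} We construct $s_k$, $t_k$ and $\ell_k\in\cP(B(x,s_k))$ such that
\[
|v-\ell_k|\le t_ks_k^2\ \text{ on }B(x,s_k),\qquad t_k\ge t_0(2s_k)^{-\eps}.
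\]
Start with $s_0=\frac12$, $t_0=4A/\eta$ and $\ell_0=0$. At stage $k$, rescale $B(x,s_k)$ to unit size. The Laplacian of $s_k^{-2}(v-\ell_k)$ then has $L^q$ norm at most $As_k^{-\eps}\le\eta t_k$.

If $s_k$ is $\eta$-conical, Step 1 gives $\ell_{k+1}$ with $s_{k+1}=\theta s_k$ and $t_{k+1}=\theta^{-\eps}t_k$. Otherwise put $\ell_{k+1}=\ell_k$, $s_{k+1}=s_k/2$ and $t_{k+1}=4t_k$. By (A) the second case occurs at most $K$ times, so $t_k\le4^Kt_0(2s_k)^{-\eps}$. Since $s_{k+1}\ge\eta s_k$, the estimate follows for every $s$.
\end{proof}

\begin{cor}\label{dom}
If $v\in\cD(U)$, then $v$ is locally Lipschitz on $U$, and $v$, $\nabla v$ and $\ddb v$ lie in $\cB(U)$.
\end{cor}

\begin{proof}
Let $\ell_s$ be the functions given by Proposition~\ref{lin} at a point $x$. By (C), the gradient of $\ell_s-\ell_{s/2}$ is $O(s^{1-\eps})$ on $B(x,s/4)$. Summing over dyadic scales shows that $\ell_s$ is Lipschitz on $B(x,s/4)$, uniformly in $s$. Hence the oscillation of $v$ there is $O(s)$, and $v$ is Lipschitz. Now use interior estimates on $B(x,s)$, with $s$ a small fixed multiple of $\rho(x)$. Applied to $v-v(x)$ they give the bounds on $\nabla v$. Applied to $v-\ell_s$ they give the bounds on $\ddb v$.
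\end{proof}

We also record a Calder\'on--Zygmund inequality whose constant does not depend on the curvature.

\begin{cor}
For $1<p<\infty$ and $(Z,x_0)\in\cK$,
\[
\|\ddb v\|_{L^p(B(x_0,1/2))}\le C(n,\kappa,p)\Big(\|\Delta v\|_{L^{2np}(B(x_0,1))}+\sup_{B(x_0,1)}|v|\Big).
\]
\end{cor}

\begin{proof}
Take $\eps=1/p$ in Proposition~\ref{lin}. Cover $B(x_0,\frac12)\cap\cR$ by balls $B(x_i,\rho(x_i)/20)$ such that the balls $B(x_i,\rho(x_i)/100)$ are disjoint. The interior $W^{2,p}$ estimate for $v-\ell$ bounds $\int|\ddb v|^p$ on the $i$th ball by $CA^p\rho(x_i)^{2n-1}$. The sum over $i$ is at most $CA^p\int\rho^{-1}$, and this integral is bounded by (B).
\end{proof}

\subsection{The Laplacian on a cone}

Fix a cone $(C,o)\in\cK$, and identify functions on $Y$ with functions of degree zero on $C\setminus\{o\}$. A \emph{$\cD$-term of order $\lambda$} is a function $r^\lambda(\log r)^lb(y)$ with $b\in\cD(C\setminus\{o\})$. We define \emph{$\cB$-terms} in the same way, allowing tensor coefficients. By Corollary~\ref{dom}, the complex Hessian of a $\cD$-term of order $\lambda$ is a sum of $\cB$-terms of order $\lambda-2$. Homogeneous harmonic functions are $\cD$-terms.

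\begin{lem}\label{formal}
If $\lambda>2$, every scalar $\cB$-term of order $\lambda-2$ is the Laplacian of a finite sum of $\cD$-terms of order $\lambda$.
\end{lem}

\begin{proof}
Put $t=\log r$, $L=\Delta_Y+\lambda(\lambda+2n-2)$ and $c=2\lambda+2n-2$. Then
\[
2\Delta(r^\lambda t^lb)=r^{\lambda-2}\big(t^lLb+clt^{l-1}b+l(l-1)t^{l-2}b\big).
\]
Given $a\in\cB$, write $a=a_0+Lb$ with $a_0\in\ker L$ and $b\in W^{1,2}(Y)$. Away from $o$, the Laplacian of $r^\lambda b$ lies in every $L^q_{\rm loc}$. So $b$ is bounded and $r^\lambda b\in\cD$, and then $b\in\cD$ by Corollary~\ref{dom}. The function
\[
r^\lambda\Big(t^lb+\frac{t^{l+1}a_0}{c(l+1)}\Big)
\]
solves $2\Delta v=r^{\lambda-2}t^la$ up to $\cB$-terms with lower powers of $t$. We conclude by induction on $l$.
\end{proof}

\begin{lem}\label{camp}
Let $\gamma>0$ with $\gamma\notin\Sigma$. Suppose that for each small $s$ there is a bounded harmonic function $h_s$ on $B_s$ with $|v-h_s|\le Cs^\gamma$ there. Then $v=H+O(r^\gamma)$, where $H$ is a finite sum of homogeneous harmonic functions of degree less than $\gamma$. If the $h_s$ are pluriharmonic, then so is $H$.
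\end{lem}

\begin{proof}
Let $\Pi$ be the projection onto the components of degree less than $\gamma$, and let $\gamma_+>\gamma$ be the next element of $\Sigma$. Put $s_k=2^{-k}s_0$ and $d_k=h_{s_{k+1}}-h_{s_k}$. By \eqref{sep}, the component of $d_k$ of degree $\lambda<\gamma$ is at most $Cs_k^{\gamma-\lambda}r^\lambda$. Also $|(1-\Pi)d_k|\le Cs_k^{\gamma-\gamma_+}r^{\gamma_+}$ on $B_{s_{k+2}}$. So the series $H=\Pi h_{s_0}+\sum_k\Pi d_k$ converges, and on $B_{s_{m+1}}$
\[
v-H=(v-h_{s_m})+(1-\Pi)h_{s_0}+\sum_{k<m}(1-\Pi)d_k-\sum_{k\ge m}\Pi d_k=O(s_m^\gamma).\qedhere
\]
\end{proof}

\section{Conormal regularity}\label{S4}

\begin{lem}\label{vf}
If $V$ is a holomorphic vector field on $U\cap\cR$, then $|V|_\omega$ is locally bounded on $U$.
\end{lem}

\begin{proof}
Let $\omega_E$ be the Euclidean metric induced by a local embedding of $Z$. By normality $V$ maps the coordinate functions to holomorphic functions on $U$, so $|V|_{\omega_E}$ is locally bounded. By (C) we have $\omega\ge c\,\omega_E$. Therefore $|V|_\omega^2\le C\omega^n/\omega_E^n$.

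Let $\Omega$ be a local generator of a multiple $mK_Z$. The logarithm of the ratio of $\omega^n$ to $|\Omega|^{2/m}$ is a multiple of a local potential plus a pluriharmonic function, so it is bounded. Since $Z$ is log terminal, $\omega^n$ has an $L^{1+\eps}$ density on a resolution, and $\log(\omega^n/\omega_E^n)$ has logarithmic poles there. It follows that $f=\log(1+|V|^2_\omega)$ lies in $L^{10}_{\rm loc}$.

Bochner's formula gives $\Delta f\ge-1$ on $\cR$. By \eqref{cut} and H\"older's inequality, $\int f^2|\nabla\chi_\sigma|^2\to0$ locally. Caccioppoli's inequality then shows that $f$ lies in $W^{1,2}_{\rm loc}(U)$ and is a weak subsolution on $U$. By (C) it is locally bounded.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
Let $\mu$ be the Einstein constant, and write
\begin{equation}\label{ke}
(\ddb\varphi)^n=e^{-\mu\varphi}\,dV .
\end{equation}
In holomorphic coordinates on $\cR$, the logarithm of the density of $dV$ is pluriharmonic. Hence the divergence of each $V_i$ with respect to $dV$ is pluriharmonic, and so are its iterated derivatives along the $V_i$. All of these functions are locally bounded and harmonic, so they lie in $\cB(U)$.

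For a word $I$ in the fields $V_i$, let $\varphi_I$ be the corresponding derivative of $\varphi$. We show by induction on $|I|$ that $\varphi_I\in\cD(U)$. The theorem then follows from Corollary~\ref{dom}. For the empty word, $\Delta\varphi=n$.

Let $|I|=k\ge1$, so that $\varphi_I=V\varphi_{I'}$ with $|I'|=k-1$. By Lemma~\ref{vf} and interior estimates, $V$ is bounded and lies in $\cB$. By induction and Corollary~\ref{dom}, the same is true of $\nabla\varphi_{I'}$. So $\varphi_I$ is locally bounded and lies in $\cB$.

Now apply the corresponding Lie derivatives, which commute with $\ddb$, to \eqref{ke}, and divide by $\omega^n$. The left side becomes $\Delta\varphi_I$ plus contractions of products of forms $\ddb\varphi_J$ with $|J|<k$. The right side becomes a polynomial in the $\varphi_J$ with $|J|\le k$ and in the pluriharmonic functions above. All of these terms lie in $\cB$, and therefore so does $\Delta\varphi_I$.
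\end{proof}

For example, suppose that $U$ is biholomorphic to $U'\times Z'$, where $U'\subset\CC^k$ is open and $Z'$ has arbitrary singularities. Then $\varphi$ is smooth in the $\CC^k$ variables, and all of these derivatives are Lipschitz on $U$. Since $\omega\ge c\,\omega_E$, it restricts to a smooth K\"ahler potential on every slice $U'\times\{z'\}$, including the slices in the singular set.

\section{Small perturbations of the Monge--Amp\`ere equation}\label{S5}

A \emph{KE perturbation} on $U\subset Z$ is a bounded smooth function $v$ on $U\cap\cR$ such that $\omega_v=\omega+\ddb v$ is a KE metric with Einstein constant in $[-1,1]$. Nothing is assumed about the geometry of $\omega_v$ near the singular set. Put
\[
e(v)=\log(\omega_v^n/\omega^n).
\]
The class of KE perturbations is preserved when we subtract an element of $\cP$, or dilate by a factor at least one. The function $e(v)$ does not change under either operation.

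\subsection{Convergence to harmonic functions}

\begin{lem}\label{savin}
There is $t_*>0$ with the following property. Suppose that $\rho(x)=1$, and that $v$ is a KE perturbation on $B(x,1)$ with $|v|,|e(v)|\le t\le t_*$. Then $|\nabla^jv|\le C_jt$ on $B(x,\frac12)$ for all $j$.
\end{lem}

\begin{proof}
Let $\mu$ be the Einstein constant of $\omega_v$. The function $f=e(v)+\mu v$ is bounded by $2t$ and has constant Laplacian, so its derivatives are $O(t)$ in the interior. On each small ball, the implicit function theorem gives a solution $v'$ of $\omega_{v'}^n=e^{f-\mu v'}\omega^n$ that is $O(t)$ with its derivatives. Savin's small perturbation theorem \cite{Sa} states that a solution which is sufficiently close in $C^0$ to a smooth elliptic solution is close to it in $C^{2,\alpha}$ in the interior. It applies to $v$ and $v'$. The difference $v-v'$ then solves a uniformly elliptic linear equation, and the Schauder estimates finish the proof.
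\end{proof}

The next lemma excludes concentration at the singular set. It plays the role of the non-concentration estimate in \cite{CS}. Our proof is an energy argument that uses only the Sobolev inequality of the background metric.

\begin{lem}\label{unif}
Let $(Z_j,x_j)\to(Z,x_0)$ in $\cK$. Let $v_j$ be KE perturbations on $B(x_j,1)$ with $|v_j|\le t_j\to0$ and $\sup|e(v_j)|=o(t_j)$. Then a subsequence of $v_j/t_j$ converges, locally uniformly on $B(x_0,1)$, to a harmonic function.
\end{lem}

\begin{proof}
By Lemma~\ref{savin}, a subsequence of $\bar v_j=v_j/t_j$ converges smoothly on compact subsets of the regular set. There $\Delta v_j=e(v_j)+O(t_j^2)$, so the limit $h$ is harmonic. Being bounded, it extends to a continuous harmonic function. Let $y_j\to y\in B(x_0,1)$ with $y_j$ regular, and put $c=h(y)$. It suffices to show that every such sequence has a subsequence along which $\bar v_j(y_j)\to c$.

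Fix a tangent cone $C_y$ at $y$. After passing to a subsequence, we can choose scales $s_j\to0$ so slowly that the following hold when lengths are multiplied by $s_j^{-1}$:
\begin{itemize}
\item $(Z_j,y_j)$ converges to $C_y$ with its vertex;
\item $\tau_j=t_j/s_j^2\to0$;
\item $\bar v_j\to c$ uniformly on $B(y_j,1)\cap\{\rho\ge\sigma_j\}$, for some $\sigma_j\to0$.
\end{itemize}
We work at this scale and drop the index $j$. The form $\omega+\tau\ddb\bar v$ is positive, and its volume form is $(1+O(\tau))\omega^n$.

By (D) there are potentials for $\omega$ that converge uniformly near the vertex. Their limit differs from $r^2/2$ by an element of $\cP$, which (D) allows us to approximate. So there are $a\in(0,1)$ and potentials $\psi$ on $B(y_j,a)$ that converge uniformly to $r^2/2$. Put $\Lambda=32/a^2$ and
\[
w=\pm(\bar v-c)-\Lambda\psi .
\]
For large $j$ we have $w<0$ outside $B(y_j,a/2)$. By (B), $\Vol\{w>\gamma\}\to0$ for each $\gamma>0$.

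Up to a constant, $\tau w=\psi_1-\psi_2$, where
\[
(\psi_1,\psi_2)=\big(\psi+\tau\bar v,\ (1+\Lambda\tau)\psi\big)\quad\text{or}\quad
\big((1-\Lambda\tau)\psi,\ \psi+\tau\bar v\big),
\]
according to the sign. Both functions are bounded and plurisubharmonic. Put $\theta_i=\ddb\psi_i$ and $T=\sum_{i=0}^{n-1}\theta_1^i\wedge\theta_2^{n-1-i}$. In either case $T$ is closed, $T\ge\frac12\omega^{n-1}$, and
\[
\ddb w\wedge T=\tau^{-1}(\theta_1^n-\theta_2^n)\ge-C\Lambda\,\omega^n .
\]
Multiply by $(w-k)_+$, where $k\ge\gamma$, and integrate by parts. This is justified on a resolution of singularities by the theory of bounded plurisubharmonic functions \cite{BT}, in which none of the measures involved charges an analytic set. We obtain
\[
\int|\nabla(w-k)_+|^2\omega^n\le C\Lambda\int(w-k)_+\,\omega^n\qquad(k\ge\gamma).
\]
The Sobolev inequality and Stampacchia's iteration now give
\[
\sup w\le\gamma+C\Lambda\Vol\{w>\gamma\}^{1/n}=\gamma+o(1).
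\]
Since $\psi(y_j)\to0$ and $\gamma$ is arbitrary, $\bar v_j(y_j)\to c$.
\end{proof}

\subsection{Estimates down to an arbitrary power of the perturbation}

\begin{prop}\label{key}
Let $M\ge1$ and $0<\eps\le1/(2M)$. Let $(Z,x_0)\in\cK$, and let $v$ be a KE perturbation on $B(x_0,1)$ with $|v|,|e(v)|\le\delta$. Put $\sigma=\delta^M$. If $\delta$ is small enough, depending on $n,\kappa,M,\eps$, then the following hold on $B(x_0,\frac12)$.
\begin{enumerate}
\item[(i)] $|\nabla^j\ddb v|\le C_j\,\delta\rho^{-j-\eps}$ wherever $\rho\ge\sigma$.
\item[(ii)] There is a function $w$ with $\Delta w=\mathbf 1_{\{\rho<\sigma\}}\Delta v$ and $|w|\le C\sigma^{1/n}$.
\end{enumerate}
The constants do not depend on $\delta$ or $v$.
\end{prop}

\begin{proof}
Step 1 in the proof of Proposition~\ref{lin} also holds for KE perturbations, under the hypotheses $|v|\le t\le\eta$ and $|e(v)|\le\eta t$. The only change is that \eqref{conv} now comes from Lemma~\ref{unif}.

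Run Step 2 of that proof with $t_0=4\delta/\eta$. The hypothesis on $e(v)$ persists because $t_k$ increases. The hypothesis $t_k\le\eta$ persists as long as $s_k\ge\sigma/2$, because then $t_k\le C\delta\sigma^{-\eps}\le C\delta^{1/2}$. So for $x\in B(x_0,\frac12)$ and $\sigma/2\le s\le\frac12$ there is $\ell\in\cP(B(x,s))$ with
\begin{equation}\label{flat}
|v-\ell|\le C\delta s^{2-\eps}\le C\delta^{1/2}s^2\qquad\text{on }B(x,s).
\end{equation}
Taking $s=\rho(x)/2$ and applying Lemma~\ref{savin} proves (i).

For (ii), let $E=\{\rho<\sigma\}\cap B(x_0,\frac12)$ and $m=\mathbf 1_E\Delta v$. Since $\omega_v>0$, we have $\Delta v>-n$, and so $|m|\le\Delta v+2n$.

We first bound the mass of $m$. On a ball $B(x,2\sigma)$ with $x\in E$, \eqref{flat} gives $|v-\ell|\le\sigma^2$. Take a Lipschitz cutoff $\chi$ for this ball, equal to one on $B(x,\sigma)$. Caccioppoli's inequality and \eqref{cut} give $\int\chi^2|\nabla(v-\ell)|^2\le C\sigma^{2n+2}$. Integrating $\chi^2\Delta(v-\ell)$ by parts then gives
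\[
\int_{B(x,\sigma)}(\Delta v+2n)\le C\sigma^{2n}.
\]
By (B), $E$ is covered by $C\sigma^{3-2n}$ such balls. Thus $\|m\|_{L^1}\le C\sigma^3$.

Put $B=B(x_0,\frac34)$, $w=-G_Bm$ and $W=G_B|m|$, so that $|w|\le W$. For a ball $B'\subset B$ and a bounded $\ell\in\cP(B')$, the maximum principle on an exhaustion of $B'\cap\cR$ gives
\begin{equation}\label{loc}
G_{B'}|m|\le G_{B'}(\Delta v+2n)\le2\sup_{B'}|v-\ell|+2n\,G_{B'}1 .
\end{equation}
In particular $W$ is bounded.

Now let $x\in B(x_0,\frac12)$ and $B'=B(x,\sigma^{1/n})$. On $B'$ we have $W=G_{B'}|m|+h$, where $h$ is harmonic and $0\le h\le W$. By \eqref{loc}, \eqref{flat} and \eqref{green}, the first term is at most $C\sigma^{2/n}$. By the mean value inequality and \eqref{green},
\[
h(x)\le C\sigma^{-2}\|W\|_{L^1}\le C\sigma^{-2}\|m\|_{L^1}\le C\sigma .
\]
This proves (ii).
\end{proof}

\section{Existence of the expansion}\label{S6}

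We now prove Theorem~\ref{T1}. At a smooth point it is Taylor's theorem in normal coordinates. We therefore assume that $o$ is singular. Then $\rho\le r$, and $\rho$ is homogeneous of degree one near $o$.

\medskip\noindent{\bf The leading term.}
We use the theorem of Chiu and Sz\'ekelyhidi \cite[Theorem 1.1]{CS}. At a conical point of a limit space, it provides a biholomorphism of germs $\Phi:(C,o)\to(Z,x)$, a number $\alpha>0$, and functions $u^{(s)}$ on $B_s$ for all small $s$, such that
\[
\Phi^*\omega=\omega_C+\ddb u^{(s)},\qquad \sup_{B_s}|u^{(s)}|\le Cs^{2+\alpha}.
\]
We may decrease $\alpha$ so that $\alpha<1$ and $2+\alpha\notin\Sigma$. The differences $u^{(s_0)}-u^{(s)}$ are pluriharmonic. So Lemma~\ref{camp} gives a single function $u=u^{(s_0)}-H$ with
\[
\Phi^*\omega=\omega_C+\ddb u,\qquad u=O(r^{2+\alpha}).
\]
From here on we use only this bound and the Einstein equation.

Let $\mu$ be the Einstein constant. Then $e(u)=F-\mu r^2/2-\mu u$, where $F$ is pluriharmonic. Under blow-up at $o$ the potentials converge uniformly to $r^2/2$, so their Monge--Amp\`ere measures converge weakly on $\cR$. This forces $F(o)=0$, and hence $e(u)=O(r)$. After rescaling $B_s$ to unit size, Proposition~\ref{key} therefore applies to $u$ with $\delta=Cs^\alpha$. We write the equation as
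\begin{equation}\label{ma}
\Delta u=e^{F-\mu r^2/2-\mu u}-1-Q(\ddb u),\qquad
Q(\theta)=\sum_{k=2}^n\binom nk\frac{\theta^k\wedge\omega_C^{n-k}}{\omega_C^n}.
\end{equation}

\medskip\noindent{\bf The inductive statement.}
For a tensor $T$, write $T=\cO(\nu)$ if for all $j$, $M$ and $\eps>0$
\[
|\nabla^jT|\le Cr^{\nu-\eps}\rho^{-j}\qquad\text{on }\{\rho\ge r^M\},\ \text{for small }r.
\]
Orders add under multiplication. On $\{\rho\ge r^M\}$ we have $(\rho/r)^{-\eps}\le r^{-M\eps}$, so a $\cB$-term of order $\nu$ is $\cO(\nu)$. If $y$ lies in this set and is close to $o$, then $B(y,\rho(y)/2)\subset\{\rho\ge r^{M+1}\}$. We may therefore use interior estimates on such balls.

Consider the following assertion.
\begin{enumerate}
\item[$(S_\nu)$] There is a finite sum $P$ of $\cD$-terms of order at least $2+\alpha$ such that $u-P=O(r^{\nu-\eps})$ for every $\eps>0$, and $\ddb(u-P)=\cO(\nu-2)$.
\end{enumerate}
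Proposition~\ref{key}(i), applied for each point $y$ on the ball $B_{4r(y)}$, shows that $(S_{2+\alpha})$ holds with $P=0$. We prove that $(S_\nu)$ implies $(S_{\nu'})$, where $\nu'=\nu+\alpha$.

\medskip\noindent{\bf Solving away the nonlinear terms.}
Assume $(S_\nu)$. Interior estimates give $u-P=\cO(\nu)$. Both $\ddb u$ and $\ddb P$ are $\cO(\alpha)$, so
\[
Q(\ddb u)=Q(\ddb P)+\cO(\nu'-2).
\]
Expand $F$ by \eqref{sep}, and expand the exponential in \eqref{ma}. We find that $\Delta u=R+\cO(\nu'-2)$, where $R$ is a finite sum of $\cB$-terms of order at least $\alpha$. By Lemma~\ref{formal}, $R=\Delta P_1$ for a finite sum $P_1$ of $\cD$-terms of order at least $2+\alpha$. Thus
\begin{equation}\label{err}
\Delta(u-P_1)=\cO(\nu'-2).
\end{equation}

\medskip\noindent{\bf Removing the region near the singular set.}
The estimate \eqref{err} says nothing where $\rho$ is extremely small, and Proposition~\ref{key}(ii) compensates for this. Fix $\eps\in(0,\alpha)$, $q=2n/\eps$ and $N\ge\nu'$. We claim that for each small $s$ there is a function $w_s$ on $B_s$ with
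\begin{equation}\label{claim}
|w_s|\le Cs^N,\qquad
\Big(s^{-2n}\int_{B_s}|\Delta(u-w_s-P_1)|^q\Big)^{1/q}\le Cs^{\nu'-2-\eps}.
\end{equation}

To see this, apply Proposition~\ref{key} on $B_{2s}$ with a large exponent $M_1$, so that $\sigma$ is comparable to $s^{\alpha M_1}$. Put $E_s=B_s\cap\{\rho<2s\sigma\}$. We obtain $w_s$ with $\Delta w_s=\mathbf 1_{E_s}\Delta u$ and $|w_s|\le Cs^2\sigma^{1/n}$.

The set $B_s\setminus E_s$ lies in $\{\rho\ge r^{M_2}\}$ for some $M_2$ that does not depend on $s$. There \eqref{err} bounds $|\Delta(u-w_s-P_1)|$ by $Cs^{\nu'-2-\eps}$. On $E_s$ we have
\[
|\Delta(u-w_s-P_1)|=|\Delta P_1|\le C(\rho/s)^{-1/q}.
\]
By (B), this set contributes at most $C\sigma^{2/q}$ to the norm in \eqref{claim}. Taking $M_1$ large proves the claim.

\medskip\noindent{\bf Improving the remainder.}
By \eqref{claim} and \eqref{green}, $u-P_1$ is within $Cs^{\nu'-\eps}$ of a harmonic function on each $B_s$. For small $\eps$, the interval $[\nu'-\eps,\nu')$ does not meet $\Sigma$. Lemma~\ref{camp} then gives a finite sum $H$ of homogeneous harmonic functions, independent of $\eps$, such that
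\[
u-P'=O(r^{\nu'-\eps}),\qquad P'=P_1+H .
\]
Since $u-P_1=O(r^{2+\alpha-\eps})$ for all $\eps>0$, the components of $H$ have degree at least $2+\alpha$.

It remains to estimate the complex Hessian. Let $y\in\{\rho\ge r^M\}$, and write $r$ and $\rho$ for the values at $y$. Put $s=4r$ and take $N\ge\nu'+2M$. Apply Proposition~\ref{lin} to $u-w_s-P'$ on the rescaled ball $B_s$, using \eqref{claim}. This gives $\ell\in\cP(B(y,\rho/2))$ with
\[
|u-P'-\ell|\le Cs^{\nu'-\eps}(\rho/s)^{2-\eps}+Cs^N\le Cr^{\nu'-2-M\eps}\rho^2\qquad\text{on }B(y,\rho/2).
\]
By \eqref{err}, $\Delta(u-P'-\ell)=\cO(\nu'-2)$ on this ball. Since $\eps$ is arbitrary, interior estimates give $\ddb(u-P')=\cO(\nu'-2)$. This proves $(S_{\nu'})$.

\medskip\noindent{\bf Conclusion.}
We now have $(S_\nu)$ for all $\nu$. If a finite sum of $\cD$-terms is $O(r^{\nu-\eps})$ for all $\eps>0$, then its terms of order less than $\nu$ cancel. So the sums $P$ in these statements are truncations of a single series $\sum u_\lambda$, up to terms that can be absorbed in the remainder. This gives \eqref{exp0} and \eqref{exp2}. The coefficients are Lipschitz by Corollary~\ref{dom}, and the proof of Theorem~\ref{T1} is complete.\qed

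\subsubsection*{The terms of the expansion}

Substitute the series into \eqref{ma} and compare terms of equal order. We find that $\Delta u_\lambda$ is a polynomial in $r^2$, the homogeneous components of $F$, and the quantities $u_{\lambda'}$ and $\ddb u_{\lambda'}$ with $\lambda'<\lambda$.

It follows that $\lambda-2$ lies in the additive semigroup generated by the number $2$, the degrees of the nonconstant homogeneous holomorphic functions on $C$, and the numbers $\lambda'-2$ with $\lambda'\in\Sigma$ and $\lambda'>2$. Also, if the first nonzero term has order less than $3$, then it is harmonic and contains no logarithm.

\begin{prop}\label{edge}
Suppose that $C=\CC^k\times C'$ is a product of K\"ahler cones. Let $z$ be the coordinate on $\CC^k$, and let $(r',y')$ be polar coordinates on $C'$. Then each $u_\lambda$ is a finite sum of terms
\[
z^I\bar z^J\,(r')^{\lambda-|I|-|J|}(\log r')^l\,b(y'),\qquad |I|+|J|\le\lambda,
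\]
with $b$ Lipschitz on the link of $C'$.
\end{prop}

\begin{proof}
Constant vector fields on $\CC^k$ are bounded and parallel, and they commute with $\Delta$. We show by induction on $\lambda$ that every derivative of $u_\lambda$ along such fields lies in $\cD(C)$.

This property holds for $r^2$. It holds for homogeneous harmonic functions by repeated use of (C). By the inductive hypothesis and Corollary~\ref{dom}, all such derivatives of $\Delta u_\lambda$ therefore lie in $\cB(C)$. Since $u_\lambda$ is locally bounded, it lies in $\cD(C)$, and so it is locally Lipschitz. Its first derivatives along $\CC^k$ are then locally bounded and lie in $\cD(C)$, and we can repeat the argument.

A derivative of order $m>\lambda$ has the form $r^{\lambda-m}\sum_l(\log r)^lb_l(y)$ and is bounded near $o$, so it vanishes. Hence $u_\lambda$ is a polynomial in $z$ and $\bar z$ of degree at most $\lambda$. Its coefficients are the restrictions of these derivatives to $\{0\}\times C'$, and they have the stated form.
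\end{proof}

\end{document}
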